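# Matrix Norms in Row-Order Streams: Tight Bounds, Dense and Sparse

Claude

*Autonomous unpublished manuscript*

## Abstract

How much memory is needed to estimate a norm of the singular values of a matrix that arrives as a stream? For linear sketches, the answer is now known up to polylogarithmic factors for every Schatten $p$-norm. The row-order model is far less understood. For general $n\times n$ matrices its known lower bounds are sublinear, while its known algorithms use up to quadratic space.

We determine the one-pass space complexity in this model. For even $p\ge 8$ and small constant $\epsilon$, a $(1+\epsilon)$-approximation takes $\tilde\Theta(n^{2-2/\lfloor p/4\rfloor})$ bits, and for $p=6$ it takes $\tilde\Theta(\sqrt n)$ bits. When $p$ is not an even integer, the exponent tends to $2$ as $\epsilon\to0$. Nevertheless, for every real $p>2$ the exponent is below $2$ at each fixed $\epsilon$, and $\tilde O(n)$ bits suffice for a constant-factor approximation. For sparse matrices and even $p\geq4$ the answer is $\tilde\Theta(n^{1-1/\lfloor p/4\rfloor})$, which settles the case left open by Braverman et al. The lower bounds rest on a new inequality for the Fourier coefficients of very small subsets of the orthogonal group.

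## 1 Introduction

A data matrix usually has one row per record, and it is produced, stored and scanned record by record. This access pattern is captured by the *row-order model*, in which the non-zero entries of $A\in\mathbb R^{m\times n}$ arrive sorted by row. In the more demanding *entry-wise model* they arrive in arbitrary order, and in the *turnstile model* an entry may be incremented and decremented many times. We consider one-pass algorithms and measure their memory.

The standard summaries of the singular values $s_1(A)\ge s_2(A)\ge\cdots$ are the *Schatten $p$-norms*
$$\|A\|_p=\Big(\sum_j s_j(A)^p\Big)^{1/p},\qquad p>0 .$$
They include the nuclear norm ($p=1$) and the Frobenius norm ($p=2$).

Braverman, Chestnut, Krauthgamer, Li, Woodruff and Yang [BCK+18] began the study of these norms in the row-order model. They nearly characterized the case of *sparse* matrices, which have $O(1)$ non-zero entries in every row and column. We treat general matrices, and also complete the sparse case. Throughout, $p$ is a constant and $\tilde O,\tilde\Theta$ hide factors polylogarithmic in $n$.

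### 1.1 Tight Bounds for General Matrices

For $p\in\{2,4\}$, logarithmic space is known to suffice [BKKS20]. Table 1 covers all other values. For even $p\ge8$ the exponent is a step function of $p$. For example, $p=8$ and $p=10$ both cost $\tilde\Theta(n)$ bits, while $p=12$ and $p=14$ both cost $\tilde\Theta(n^{4/3})$.

| which $p$ | previous lower bound | previous upper bound | this paper |
|---|---|---|---|
| $6$ | $n^{1/3}$ | $n^{2/3}$ | $\tilde\Theta(n^{1/2})$ |
| even, $p\ge8$ | $n^{1-4/p}$ | $n^{2-8/p}$ | $\tilde\Theta(n^{2-2/\lfloor p/4\rfloor})$ |
| not even | $n^{1-\delta}$ | $n^2$ | $\Omega(n^{2-\delta})$ |

*Table 1: Space for $(1+\epsilon)$-approximation of a general $n\times n$ matrix in row order, up to polylogarithmic factors (Theorems 3.1 and 5.1). The constant $\epsilon$ is small enough in terms of $p$ and, in the last row, of an arbitrary $\delta>0$.*

The same method gives a lower bound of $\Omega(n^{2-4/p})$ bits in the entry-wise model, for even $p\ge4$. The one-pass sketches of [LNW14, BCK+18] are therefore optimal up to polylogarithmic factors, even when no entry is ever updated.

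**Techniques.** Our algorithms split the Gram matrix as $AA^T=L+L^T$ with $L$ lower triangular. A single pass can apply $L$ to a vector any constant number of times, and the same holds for resolvents of $L$. So in a cyclic product of the matrices $L$ and $L^T$, dimension reduction is needed only where $L$ is followed by $L^T$. A product of length $p/2$ has at most $\lfloor p/4\rfloor$ such places.

The lower bounds show that this cost is unavoidable. We consider orthogonal $d\times d$ matrices $X_1,\dots,X_r$, followed in the stream by $Y_1,\dots,Y_r$. We prove that detecting a correlation between $X_1Y_1\cdots X_rY_r$ and the identity requires $\Omega(d^{2-2/r})$ bits.

The main step is Proposition 5.4. It bounds the squared Fourier coefficient of a subset of $SO(d)$ of measure $\exp(-d^{1+\alpha})$, at an irreducible representation of degree $k$ and dimension $D$, by $C^kD^\alpha$. The dependence on $D$ matters, because the usual bounds in terms of degree alone stop being useful at about $d$ bits. Our proof controls the characteristic polynomial of $X^TX'$, for independent samples $X,X'$ from the set, by a transportation argument.

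### 1.2 Algorithms for Every $p>2$

For every real $p>2$ we give two more algorithms (Theorem 4.1).

The first achieves a constant-factor approximation with $\tilde O(n)$ bits and $O(\log n)$ operations per entry. Linear sketches need dimension $\Omega(n^{2-4/p})$ for this task [LW16b].

The second achieves a $(1+\epsilon)$-approximation with $O(n^{2-\delta})$ bits, where $\delta=\delta(p,\epsilon)>0$. For $p$ not even, turnstile algorithms need $n^{2-o(1)}$ bits at every fixed $\epsilon$ [Yan26].

Thus for $p>2$, the last row of Table 1 requires $\epsilon$ to depend on $\delta$. We leave open whether the same is true for $p<2$.

### 1.3 Results for Sparse Matrices

For sparse matrices and $p\equiv2\pmod 4$, the algorithm of [BCK+18] uses $\tilde O(n^{1-4/(p+2)})$ bits. We reduce this to the optimal $\tilde O(n^{1-4/(p-2)})$, which is polylogarithmic for $p=6$ (Theorem 6.1).

This is below the bound $\Omega(n^{1-4/p})$ listed in Table 2 of [BCK+18]. There is no contradiction with their proof, whose hard instance has a column with $2n^{2/p}$ non-zero entries and so is not sparse in the above sense.

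### 1.4 Previous Work

For even $p$, the optimal dimension of a linear sketch is $\Theta(n^{2-4/p})$ [LNW14, LW16b]. Yang [Yan26] showed that it is $n^{2-o(1)}$ for all other $p$. Such bounds transfer to turnstile streams through reductions that use deletions, and they do not apply in row order.

The previous lower bounds in Table 1 are from [BCK+18], and the previous upper bound for even $p$ follows by applying their sketch to $A^TA$. Lower bounds for sparse matrices [LW16a, BCK+18, BKKS20] come from the Boolean Hidden Hypermatching problem [VY11].

Our communication problem is a non-commutative version of that problem. Interleaved products were studied over finite groups by Gowers and Viola [GV15]. Over the unitary group, Arunachalam, Girish and Lifshitz [AGL23] proved an $\Omega(\sqrt d)$ bound for interactive protocols. They used the level inequalities of Ellis, Kindler, Lifshitz and Minzer [EKLM24], a form of which we need for $p=6$.

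Our algorithms borrow the insertion of independent sketches into a trace from [BCK+18]. Sums over increasing cycles appear in [KV17]. Applying a resolvent of $L$ is a damped Kaczmarz iteration, and the related iteration of Oja was analyzed in adversarial row order in [PX24]. Sampling an item and collecting its later neighbors is familiar from triangle counting [JG05].

## 2 Notation and Preliminaries

Inputs have $m\le\mathrm{poly}(n)$ rows $a_1,\dots,a_m$ and integer entries bounded by $\mathrm{poly}(n)$. A word has $O(\log n)$ bits, and algorithms succeed with probability at least $2/3$. We assume $\epsilon\ge1/n$ and $A\neq0$, so additive errors $n^{-C}$ are negligible for large $C$. The constants $c,C$ may change between occurrences and, outside the appendices, may depend on $p$.

We write $\|\cdot\|$ for the operator norm, $\|\cdot\|_F$ for the Frobenius norm, and $|\cdot|$ for Euclidean length. Put
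$$q=p/2,\qquad G=AA^T,\qquad\text{so that}\quad \|A\|_p^p=\|G\|_q^q .$$
Let $L$ agree with $G$ below the diagonal, equal half of $G$ on the diagonal, and vanish above it. With $U=L^T$ we have $G=L+U$. Macaev's theorem [GK70, Chapter III] gives the first inequality below, and $\operatorname{rank}G\le n$ gives the second:
$$\|L\|_b\le C_b\|G\|_b\quad(1<b<\infty),\qquad\quad \|G\|_b^b\le n^{\max(0,\,1-b/q)}\|G\|_q^b. \tag{1}$$

A *sketch of width $t$* is a matrix $Q=SS^T/t$, where $S$ has $t$ columns and its entries are four-wise independent uniform signs.

**Lemma 2.1.** *Let $Q_1,\dots,Q_z$ be independent sketches of widths $t_1,\dots,t_z$, and let $M_1,\dots,M_z$ be complex square matrices. Then $Y=\operatorname{Tr}(Q_1M_1\cdots Q_zM_z)$ has mean $\operatorname{Tr}(M_1\cdots M_z)$, and*
$$\operatorname{Var}Y\le\sum_{\emptyset\ne J\subseteq[z]}\ \prod_{l\in J}\frac{2}{t_l}\|M_{J,l}\|_F^2 .$$
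*Here the* segment *$M_{J,l}$ is the product $M_lM_{l+1}\cdots$, continued cyclically and stopped just before the next index in $J$.*

*Proof.* Let $E_l=Q_l-I$. It has mean zero, and for every matrix $M$,
$$\mathbb E|\operatorname{Tr}(E_lM)|^2=\frac1{t_l}\sum_{i<j}|M_{ij}+M_{ji}|^2\le\frac2{t_l}\|M\|_F^2 .$$
So the covariance operator of $E_l$ has norm at most $2/t_l$.

Expand $Y$ according to the set $J$ of positions at which $E_l$ is chosen rather than $I$. Different terms are orthogonal. The term for $J$ is a linear form in $\bigotimes_{l\in J}E_l$, whose coefficients are a rearrangement of the entries of $\bigotimes_{l\in J}M_{J,l}$. By independence, the covariance operator of $\bigotimes_{l\in J} E_l$ has norm at most $\prod_{l\in J}2/t_l$. ∎

## 3 New Estimator for General Matrices (and Even $p$)

**Theorem 3.1.** *Let $p\ge6$ be even and $r=\lfloor p/4\rfloor$. There is a one-pass row-order algorithm that $(1+\epsilon)$-approximates $\|A\|_p$ using*

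- *$O(\epsilon^{-2}\sqrt n\log^4n)$ words if $p=6$;*
- *$O(\epsilon^{-3}n\log^3n)$ words if $p=10$;*
- *$O(\epsilon^{-2}n^{2-2/r})$ words otherwise.*

We first describe what one pass can compute. We then give the basic estimator, followed by the two cases that need an additional idea.

### 3.1 Online Vectors

For $\sigma>0$ define
$$H_\sigma=L(\sigma I+L)^{-1},\qquad\text{and note that}\quad L=\sigma H_\sigma+LH_\sigma. \tag{2}$$
Since $x^TLx=x^TGx/2\ge0$, we have $|(\sigma I+L)x|^2\ge\sigma^2|x|^2+|Lx|^2$. Hence
$$\|(\sigma I+L)^{-1}\|\le1/\sigma,\qquad s_j(H_\sigma)\le\min\{1,\,s_j(L)/\sigma\}. \tag{3}$$

Call a vector $x\in\mathbb R^m$ *online* if $x_i$ is available once row $i$ has been read. A vector of fresh random signs is online. The inner product of two online vectors can be accumulated without storing either one.

**Lemma 3.2.** *If $x$ is online, then so are $Lx$ and $H_\sigma x$. Each costs $O(n)$ additional words and $O(1)$ operations per non-zero entry of $A$.*

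*Proof.* We have $(Lx)_i=\langle a_i,\sum_{j<i}x_ja_j\rangle+\frac12|a_i|^2x_i$. Also $H_\sigma x=x-\sigma y$, where $y=(\sigma I+L)^{-1}x$ satisfies
$$y_i=\frac{x_i-\langle a_i,\sum_{j<i}y_ja_j\rangle}{\sigma+|a_i|^2/2}.$$
In both cases it suffices to store the current row and one running sum in $\mathbb R^n$. ∎

Words of $O(\log n)$ bits suffice here, because we only use $\sigma$ with $|\log\sigma|=O(\log n)$. Round each $y_i$ to a multiple of $n^{-C}$ before adding it to the running sum. The result solves $(\sigma I+L)y=x+x'$ exactly, with $|x'_i|\le(\sigma+|a_i|^2)n^{-C}$. By (3), the error is negligible.

### 3.2 The Cases $p=8$ and $p\ge12$

Expand $\operatorname{Tr}G^q=\operatorname{Tr}(L+U)^q$ into the traces of $2^q$ words in the letters $L,U$. After a cyclic shift, each word has the form $M_1\cdots M_z$ with $M_l=U^{b_l}L^{c_l}$, where either $z=1$ or all $b_l,c_l\ge1$. Thus $z\le\lfloor q/2\rfloor=r$.

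Take sketches of width $t=\lceil n^{1-2/r}\rceil$, and estimate the trace of the word by
$$\operatorname{Tr}(Q_1M_1\cdots Q_zM_z)=t^{-z}\operatorname{Tr}\prod_{l=1}^z(L^{b_l}S_l)^T(L^{c_l}S_{l+1}),\qquad S_{z+1}=S_1. \tag{4}$$
The columns of $L^{b_l}S_l$ and $L^{c_l}S_{l+1}$ are online, so this takes $O(tn)$ words.

To bound the variance, normalize $\|G\|_q=1$. By Hölder's inequality and (1), a segment $M$ with $a$ letters satisfies
$$\|M\|_F^2\le\|L\|_{2a}^{2a}\le Cn^{\max(0,\,1-2a/q)} .$$
Consider a set $J$ of size $u\le r$ in Lemma 2.1. We claim that the product of these powers of $n$ is at most $t^u$.

If every segment has at most $q/2$ letters, the product is $n^{u-2}\le t^u$. Otherwise one segment has more than $q/2$ letters. The others have at least two each, so $u-1<q/4$ and the product is at most $n^{(u-1)(1-4/q)}$. For $q=2r$ this is at most $t^{u-1}$. For $q=2r+1$ we have $r\ge3$, and
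$$(u-1)\Big(1-\frac4q\Big)=(u-1)\Big(1-\frac2r\Big)+\frac{2(u-1)}{rq}\le(u-1)\Big(1-\frac2r\Big)+\frac1{2r}\le u\Big(1-\frac2r\Big).$$
This proves the claim. The variance is therefore $O(1)$, and we average $O(\epsilon^{-2})$ independent copies.

### 3.3 Schatten $10$-Norm Using Resolvents

Now $q=5$. Words with $z=1$ are handled as above with $t=1$. Every other word is, up to cyclic shift and transposition, $UL\cdot UL^2$. The product of the Frobenius norms of these two factors can be too large, since they may be dominated by singular values of different sizes. We separate the sizes using resolvents.

Let $\Lambda=\|L\|_5=O(\|G\|_5)$ and
$$K_\sigma=2\sigma H_{2\sigma}-\sigma H_\sigma=\sigma H_\sigma H_{2\sigma}.$$
Let $\sigma$ range over $2^{-h},\dots,2^{h-1}$. The sum of the $K_\sigma$ telescopes, and by (2) and (3) it is within $2^{-h}(1+\|L\|^2)$ of $L$ in operator norm. So for a suitable $h=O(\log n)$, it suffices to estimate $\sum_\sigma\operatorname{Tr}(UL\,K_\sigma^TL^2)$.

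Put $\delta=c\epsilon/h$. In the term for $\sigma$, replace the first $L$ by $LH_{\delta\sigma}=L-\delta\sigma H_{\delta\sigma}$. By (3), $\|K_\sigma\|_{5/2}\le\Lambda^2/\sigma$, so the term changes by at most
$$\|U\|_5\cdot\delta\sigma\cdot\|K_\sigma\|_{5/2}\cdot\|L\|_5^2\le\delta\Lambda^5 .$$
The total change is at most $2c\epsilon\Lambda^5$.

The new term is $\operatorname{Tr}(M_1M_2)$, with $M_1=ULH_{\delta\sigma}$ and $M_2=K_\sigma^TL^2$. By (3) we have $\|H_\sigma\|_{10}^2\le\|H_\sigma\|_5\le\Lambda/\sigma$. Hölder's inequality with $\frac15+\frac15+\frac1{10}=\frac12$ gives
$$\|M_1\|_F^2\le\frac{\Lambda^5}{\delta\sigma},\qquad\|M_2\|_F^2\le\sigma\Lambda^5 .$$
For independent sign vectors $x,y$, Lemma 2.1 shows that
$$(x^TM_1y)(y^TM_2x)=\langle Lx,LH_{\delta\sigma}y\rangle\,\langle K_\sigma y,L^2x\rangle$$
is an unbiased estimator with variance $O(\Lambda^{10}/\delta)$. All four vectors on the right are online. Summing independent estimators over $\sigma$ takes $O(hn)$ words and gives variance $O(h^2\Lambda^{10}/\epsilon)$. We average $O(h^2/\epsilon^3)$ copies.

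### 3.4 Schatten $6$-Norm

Now $q=3$. Expanding $(L+U)^3$ gives
$$\operatorname{Tr}G^3=6\operatorname{Tr}(L^2G)-4\operatorname{Tr}L^3=6\operatorname{Tr}(L^2G)-\tfrac12\sum_i|a_i|^6 .$$
The last sum can be computed exactly.

Let $Q_1,Q_2$ be sketches on $\mathbb R^n$ of width $t=\lceil\sqrt n\rceil$, and let $Q_3=gg^T$ have width one. They are independent and stored by their seeds. Let $w(l)$ equal $1$, $\frac12$ or $0$ according as $l$ is positive, zero or negative. Then
$$Y=\sum_{i,j,k}w(k-j)\,w(j-i)\,(a_k^TQ_1a_j)(a_j^TQ_2a_i)(a_i^TQ_3a_k)$$
has mean $\operatorname{Tr}(L^2G)$. It equals $x^TL_1L_2x$, where $x=Ag$ and $L_l$ is the triangular matrix obtained from $AS_l/\sqrt t$ in place of $A$. The matrices $AS_l$ have $t$ columns, and their rows can be formed as the entries of $A$ arrive. So Lemma 3.2 computes $Y$ in $O(t)$ words.

For $|l|<m$ we have $w(l)=\int_0^{2\pi}\phi(\theta)e^{\mathrm il\theta}d\theta$, where $\phi(\theta)=\frac1{2\pi}(\frac12+\sum_{l=1}^me^{-\mathrm il\theta})$ satisfies $\int|\phi|=O(\log n)$. Let $B_\theta=\sum_je^{\mathrm ij\theta}a_ja_j^T$. Then
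$$Y=\iint\phi(\theta)\phi(\theta')\operatorname{Tr}(Q_1B_{\theta'-\theta}\,Q_2B_{-\theta'}\,Q_3B_\theta)\,d\theta\,d\theta' .$$
By Hölder's inequality, $\|B_\theta\|_b\le\|A\|_{2b}^2=\|G\|_b$. Normalize $\|G\|_3=1$. By Lemma 2.1 and (1), each trace in the integral has variance
$$O\Big(\|G\|_6^6+\frac{\|G\|_2^2\|G\|_4^4}t+\frac{\|G\|_2^6}{t^2}\Big)=O\Big(1+\frac{n^{1/3}}t+\frac n{t^2}\Big)=O(1).$$
Minkowski's inequality gives $\operatorname{Var}Y=O(\log^4n)$. Averaging $O(\epsilon^{-2}\log^4n)$ copies completes the proof of Theorem 3.1. ∎

## 4 Algorithms for Every $p>2$

**Theorem 4.1.** *Let $p>2$ be real. In one row-order pass:*

(a) *$\|A\|_p$ can be approximated within a factor depending only on $p$, using $O(n\log n)$ words and $O(\log n)$ operations per non-zero entry.*

(b) *For every $\epsilon>0$ there is $\delta>0$ such that $\|A\|_p$ can be $(1+\epsilon)$-approximated using $O_\epsilon(n^{2-\delta})$ bits.*

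Here $q>1$. Fix an even integer $k>q$ for both parts.

*Proof of (a).* Define
$$F(\sigma)=\|H_\sigma^{k/2}\|_F^2,\qquad\mathcal I=\int_0^\infty F(\sigma)\sigma^{q-1}d\sigma .$$
We show that $\mathcal I=\Theta(\|G\|_q^q)$. By (3),
$$F(\sigma)\le\|H_\sigma\|_k^k\le\sum_j\min\{1,s_j(L)/\sigma\}^k. \tag{5}$$
Integrating and using (1) gives $\mathcal I\le C\|L\|_q^q\le C\|G\|_q^q$.

For the converse, the derivative of $LH_\sigma^{k-1}$ in $\sigma$ is $-(k-1)H_\sigma^k$. By (2) and (3), $LH_\sigma^{k-1}$ tends to $L$ as $\sigma\to0$ and to $0$ as $\sigma\to\infty$. Hence
$$L=(k-1)\int_0^\infty H_\sigma^k\,d\sigma .$$
Split the integral at $u>0$. Use $\|H_\sigma^k\|\le1$ below $u$, and $\|H_\sigma^k\|_1\le F(\sigma)$ above it. This writes $G=L+L^T$ as a matrix of operator norm at most $2ku$ plus a matrix of nuclear norm at most $2k\int_u^\infty F$. Taking the trace against the projection onto the eigenvalues of $G$ above $2ku$ gives
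$$\sum_j\big(s_j(G)-2ku\big)_+\le2k\int_u^\infty F(\sigma)\,d\sigma .$$
Multiply by $u^{q-2}$ and integrate over $u>0$. The result is $\|G\|_q^q\le q(2k)^q\,\mathcal I$.

If $\sigma'/\sigma\in[\frac12,2]$, then $H_{\sigma'}$ is $H_\sigma$ times the commuting matrix $I+(\sigma-\sigma')(\sigma'I+L)^{-1}$, which has norm at most $2$. So $\mathcal I$ is within a constant factor of $\sum_\sigma\sigma^qF(\sigma)$, summed over powers of two. By (5), the terms with $|\log\sigma|>C\log n$ are negligible.

For a sign vector $x$, the quantity $\sum_\sigma\sigma^q|H_\sigma^{k/2}x|^2$ is an unbiased estimator of the remaining sum. It is a positive semidefinite quadratic form in $x$, so its variance is at most twice its squared mean. We compute a constant number of copies by Lemma 3.2 and average them. ∎

*Proof of (b).* Let $\eta$ be a small rational constant of order $\epsilon$. Let $N_M(u)$ be the number of singular values of $M$ greater than $u$. We estimate $N_G(u)$ through the symmetric matrix
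$$G_u=\sigma(H_\sigma+H_\sigma^T),\qquad\sigma=u/\eta^3 ,$$
which satisfies $\|G_u/u\|\le2/\eta^3$.

By (2), $G-G_u$ is the sum of $L(\sigma I+L)^{-1}L$ and its transpose. Write $L$ as a matrix of rank $N_L(u/\eta)$ plus a matrix of norm at most $u/\eta$. By (3), $G-G_u$ is then a matrix of rank at most $4N_L(u/\eta)$ plus a matrix of norm at most $2\eta u$. Also $s_{2j-1}(G_u)\le2s_j(L)$.

There is a polynomial $\varphi$, divisible by $x^k$ and of degree $D=D(\eta,k)$, such that
$$\mathbf 1_{|x|>1+\eta}\le\varphi(x)\le\mathbf 1_{|x|>1}+\eta\min\{1,x^k\}\qquad\text{for }|x|\le2/\eta^3 .$$
To obtain it, divide a continuous function lying between the two indicators by $x^k$, and approximate the quotient uniformly from above. Weyl's inequalities now give
$$N_G((1+3\eta)u)-E(u)\le\operatorname{Tr}\varphi(G_u/u)\le N_G((1-2\eta)u)+E(u), \tag{6}$$
where $E(u)=4N_L(u/\eta)+2\eta\sum_j\min\{1,2s_j(L)/u\}^k$.

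Let $u$ range over the integer powers of $1+\eta$, with weights $\omega_u=((1+\eta)^q-1)u^q$. For every $x\geq0$, the sum $\sum_{u<x}\omega_u$ lies between $x^q$ and $(1+\eta)^qx^q$. So the weighted sums of both $N_G$ terms in (6) are $(1\pm O(\eta))\|G\|_q^q$. The weighted sum of $E(u)$ is $O(\eta)\|L\|_q^q$. By (1),
$$\sum_u\omega_u\operatorname{Tr}\varphi(G_u/u)=(1\pm O(\eta))\|G\|_q^q. \tag{7}$$

Put $R_u=\|G\|_q^q/u^q$. Since $N_G\le n$ and $N_G$ vanishes beyond $\|G\|_q$, equation (7) remains true for any subset of the terms that includes all $u$ with $1\le R_u\le n/\eta$. We process all $u$ with $|\log u|=O(\log n)$ in parallel. Afterwards we use part (a) to select such a subset on which $\Omega(1)\le R_u\le O(n)$. From here on, constants may depend on $\eta$.

The matrix $\varphi(G_u/u)$ is a fixed linear combination of words in $H_\sigma,H_\sigma^T$, with lengths between $k$ and $D$. Estimate the trace of each word by (4), with $H_\sigma$ in place of $L$ and $t=\lceil n^{1-1/D}\rceil$. For a segment $M$ with $a$ letters, put $b=\min(2a,q)>1$. By (3) and (1),
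$$\|M\|_F^2\le\|H_\sigma\|_{2a}^{2a}\le\|H_\sigma\|_b^b\le Cn\,(R_u/n)^{b/q}.$$
The exponents $b/q$ of the segments sum to at least $1$. So each set $J$ in Lemma 2.1 contributes $O(t^{-|J|}n^{|J|-1}R_u)=O(R_u^2)$, because $|J|\le D$.

Polylogarithmically many repetitions therefore estimate all the selected traces within $\eta R_u/\log n$. This changes (7) by $O(\eta)\|G\|_q^q$, with a constant independent of $\eta$. The space is $\tilde O(n^{2-1/D})$ bits. ∎

## 5 Lower Bounds

**Theorem 5.1.** *Let $r\ge2$ be an integer. In each case below there is a constant $\epsilon>0$ such that every one-pass algorithm that $(1+\epsilon)$-approximates $\|A\|_p$ for $n\times n$ matrices needs the stated space.*

(a) *If $p>0$ is not an even integer, or is an even integer at least $4r$, the row-order model needs $\Omega(n^{2-2/r})$ bits.*

(b) *If $p=6$, the row-order model needs $\Omega(\sqrt n)$ bits.*

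(c) *If $p\ge4$ is even, the entry-wise model needs $\Omega(n^{2-4/p})$ bits.*

(d) *For $p$ as in (a), sparse matrices in row order need $\Omega(n^{1-1/r})$ bits.*

Part (d) is known [BCK+18, BKKS20]. We include it because it follows from the same reduction.

### 5.1 From Products to Schatten Norms

Let $Z_1,\dots,Z_g$ be orthogonal $d\times d$ matrices, with $g\ge2$ and $P=Z_1\cdots Z_g$. Let $Z$ be the $gd\times gd$ matrix with $Z_l$ in block $(l,l+1\bmod g)$ and zeros elsewhere. Block row $l$ of $I+\gamma Z$ depends only on $Z_l$.

**Lemma 5.2.** *Suppose that $\binom qg\neq0$, and let $\xi>0$. There are $\gamma\in(0,\frac12)$ and $\epsilon>0$, independent of $d$, such that a $(1+\epsilon)$-approximation of $\|I+\gamma Z\|_p$ distinguishes $\operatorname{Tr}P\le\xi d/3$ from $\operatorname{Tr}P\ge2\xi d/3$.*

*Proof.* Since $Z$ is orthogonal, the singular values of $I+\gamma Z$ are $|1+\gamma\zeta|$, where $\zeta$ runs over the eigenvalues of $Z$. Expanding $(1+\gamma\zeta)^q(1+\gamma\zeta^{-1})^q$ gives
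$$\|I+\gamma Z\|_p^p=\sum_{u,v\ge0}\binom qu\binom qv\gamma^{u+v}\operatorname{Tr}Z^{u-v}.$$
Now $\operatorname{Tr}Z^l=0$ for $0<|l|<g$, while $\operatorname{Tr}Z^{\pm g}=g\operatorname{Tr}P$. All the traces are at most $gd$ in absolute value. Therefore
$$\frac{\|I+\gamma Z\|_p^p}{gd}=\sum_{u\ge0}\binom qu^2\gamma^{2u}+2\binom qg\gamma^g\,\frac{\operatorname{Tr}P}d+O_{q,g}(\gamma^{g+1}).$$
The first term does not depend on the input. Take $\gamma$ small, and then $\epsilon$ small. ∎

These singular values lie in $[\frac12,\frac32]$. So rounding the entries to multiples of $d^{-2}$ changes the norm by a factor $1+o(1)$, and scaling gives an integer matrix. Permuting the rows and padding with zeros do not change the norm.

### 5.2 Hardness of Interleaved Products

Let $d=2d'+1$ be large. The irreducible representations $\rho_\lambda$ of $SO(d)$ are indexed by the partitions $\lambda$ with at most $d'$ parts. Write $|\lambda|$ for the size of $\lambda$ and $D_\lambda=\dim\rho_\lambda$. By Weyl's construction, $\rho_\lambda$ acts on the traceless tensors in the Schur module $S_\lambda(\mathbb R^d)\subseteq(\mathbb R^d)^{\otimes|\lambda|}$ [FH91, §19.5].

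Densities are taken with respect to Haar probability measure. For a density $f$ and a unitary representation $\rho$, put $\hat f(\rho)=\mathbb E_{X\sim f}\,\rho(X)$. Plancherel's formula reads
$$\int(f-1)^2=\sum_{\lambda\ne\emptyset}D_\lambda\|\hat f(\rho_\lambda)\|_F^2 .$$

For $T>0$, let $\mu_T$ be the heat kernel measure on $SO(d)$, with time normalized so that
$$\mathbb E_{P\sim\mu_T}\,\rho_\lambda(P)=h_\lambda I,\qquad h_\lambda=\exp\Big(-\frac T{d-1}\sum_i\lambda_i(\lambda_i+d-2i)\Big).$$
Chebyshev's sum inequality gives $\sum_{i\le d'}\lambda_i(d-2i)\ge d'|\lambda|$. Hence
$$h_\lambda^2\le e^{-T|\lambda|}. \tag{8}$$
Under $\mu_T$ we have $\mathbb E\operatorname{Tr}P=e^{-T}d$, and
$$\mathbb E(\operatorname{Tr}P)^2=1+D_{(2)}h_{(2)}+D_{(1,1)}h_{(1,1)}=(1+o(1))e^{-2T}d^2 .$$
So $\operatorname{Tr}P/d\to e^{-T}$ in probability as $d\to\infty$. Under Haar measure, $\operatorname{Tr}P/d\to0$.

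We consider two games, specified by the products
$$P=X_1Y_1\cdots X_rY_r\quad(\text{the }r\text{-fold game}),\qquad\quad P=X_1X_2Y\quad(\text{the triangle game}).$$
All factors except the last are independent and Haar distributed on $SO(d)$. The matrix $P$ is independent of them and determines the last factor. It is drawn either from Haar measure or from $\mu_T$.

Each $X_l$ belongs to a separate player, and these players write $s$ bits in total on a blackboard. A referee sees the blackboard and all the $Y$ matrices, and must decide which distribution was used.

**Proposition 5.3.** *There is $T=T(r)$ such that the following holds for all large odd $d$. If $s\le d^{2-2/r}$ in the $r$-fold game, or $s\le\sqrt d$ in the triangle game, then the referee's two views have total variation distance at most $0.1$.*

The proof uses the next two bounds, which are proved in Appendices A and B. In both, $C$ is an absolute constant.

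**Proposition 5.4.** *Let $0\le\alpha\le1$, and let $f\le\exp(d^{1+\alpha})$ be a density on $SO(d)$. Then for every $\lambda$,*
$$\|\hat f(\rho_\lambda)\|_F^2\le C^{|\lambda|}D_\lambda^{\alpha}.$$

**Lemma 5.5** (cf. [EKLM24]). *If $f\le e^s$ is a density on $SO(d)$ and $1\le|\lambda|\le s$, then $\|\hat f(\rho_\lambda)\|_F^2\le(Cs/d)^{|\lambda|}$.*

*Proof of Proposition 5.3.* Fix the random bits of the protocol. The transcript has the same law in both cases. The inputs consistent with it form a product set, which with probability at least $0.99$ has measure at least $2^{-s}/100$. Condition on such a transcript. The $X_l$ are then independent, with densities $f_l\le100\cdot2^s$.

When $P$ is Haar, the referee's matrices are independent and Haar. We bound the $\chi^2$-divergence from this law when $P\sim\mu_T$.

In the $r$-fold game, $Y_r^{-1}=P^{-1}X_1Y_1\cdots Y_{r-1}X_r$. Given $Y_1,\dots,Y_{r-1}$, its Fourier coefficient at $\rho=\rho_\lambda$ is
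$$h_\lambda\,\hat f_1(\rho)\rho(Y_1)\hat f_2(\rho)\cdots\rho(Y_{r-1})\hat f_r(\rho).$$
Schur orthogonality gives $\mathbb E\|M\rho(Y)M'\|_F^2=\|M\|_F^2\|M'\|_F^2/D_\lambda$ for Haar $Y$. Hence
$$\chi^2=\sum_{\lambda\neq\emptyset}h_\lambda^2\,D_\lambda^{2-r}\prod_{l=1}^r\|\hat f_l(\rho_\lambda)\|_F^2 .$$
Apply Proposition 5.4 with $\alpha=1-2/r$. The powers of $D_\lambda$ cancel. There are at most $2^k$ partitions of $k$, so (8) gives $\chi^2\le\sum_{k\ge1}(2C^re^{-T})^k$.

In the triangle game, $f_1,f_2\le e^{\sqrt d}$ and
$$\chi^2=\sum_{\lambda\ne\emptyset}h_\lambda^2\cdot D_\lambda\|\hat f_1(\rho_\lambda)\hat f_2(\rho_\lambda)\|_F^2 .$$
Let $k=|\lambda|$. If $k\le\sqrt d$, Lemma 5.5 and $D_\lambda\le d^k$ bound the factor after $h_\lambda^2$ by $C^{2k}$. If $k>\sqrt d$, Plancherel's formula and $\|\hat f_2(\rho_\lambda)\|\le1$ bound it by $\int f_1^2\le e^k$. So $\chi^2\le\sum_{k\ge1}(C'e^{-T})^k$.

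In both games, a large constant $T$ makes $\chi^2\le0.01$. The total variation distance is then at most $0.01+\frac12\sqrt{0.01}<0.1$. ∎

### 5.3 Proof of Theorem 5.1

Take $\xi=e^{-T}$ in Lemma 5.2, and $d=\Theta(n)$.

(a) Let $g=2r$ and $(Z_1,\dots,Z_g)=(X_1,Y_1,\dots,X_r,Y_r)$. The assumption on $p$ gives $\binom qg\ne0$. Stream the block rows of $I+\gamma Z$ that contain $X_1,\dots,X_r$ first, and the others afterwards. Each player runs the algorithm on their rows and writes its memory on the blackboard. The referee finishes the run.

By Lemma 5.2, the referee is correct with probability $2/3-o(1)$ in both cases. By Proposition 5.3, the memory exceeds $d^{2-2/r}/r$ bits.

(b) Argue in the same way with the triangle game and $g=q=3$.

(c) Use the $r$-fold game with $r=g=q$, and let $Z_l=X_lY_l$. Multiplying block row $l$ of $I+\gamma Z$ on the left by $X_l^T$ preserves the singular values, and turns its non-zero blocks into $X_l^T$ and $\gamma Y_l$. In the entry-wise model, all the blocks $X_l^T$ can be streamed first. The bound is $\Omega(d^{2-2/q})$.

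(d) In Boolean Hidden Hypermatching, $d$ is a multiple of $2r$. Alice holds $x\in\{\pm1\}^d$, and Bob holds a partition of $[d]$ into $r$-sets $e$ with signs $w_e$. The numbers $w_e\prod_{i\in e}x_i$ are promised to be equal. Finding their value needs $\Omega(d^{1-1/r})$ bits of one-way communication [VY11].

Let every $X_l$ be $\operatorname{diag}(x)$. Let every $Y_l$ be the permutation matrix that cyclically shifts each set $e$, except that in $Y_r$ the columns in $e$ are multiplied by $w_e$. Then $P=\pm I$ according to the answer. The reduction in (a) applies, and its matrix has two non-zero entries in each row and column. ∎

## 6 Sparse Matrices: Algorithm for Even $p$

**Theorem 6.1.** *Let $p\ge4$ be even and $r=\lfloor p/4\rfloor$. For sparse $A$, there is a one-pass row-order algorithm that $(1+\epsilon)$-approximates $\|A\|_p$ using $O(\epsilon^{-q-2}n^{1-1/r}+\log n)$ words.*

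*Proof.* There are $O(n)$ non-zero rows. Call two of them, possibly equal, adjacent if their supports meet. This graph has bounded degree. We have $\operatorname{Tr}G^q=\sum_\gamma v(\gamma)$, where $\gamma=(i_1,\dots,i_q)$ runs over closed walks and $v(\gamma)=\prod_lG_{i_li_{l+1}}$. Every row lies on $O(1)$ such walks.

Put $w_i=|a_i|^2$ and $W=\sum_iw_i^q$. By Jensen's inequality, $W\le\operatorname{Tr}G^q$. Let $w_\gamma$ be the largest weight on $\gamma$. Then $|v(\gamma)|\le\prod_lw_{i_l}$ and $\sum_\gamma w_\gamma^q=O(W)$. Call $\gamma$ *balanced* if all its weights are at least $\delta w_\gamma$, where $\delta=c\epsilon$. The other walks contribute $O(\delta W)$ in total, and we ignore them.

A row on $\gamma$ is a *source* if none of its neighbors along $\gamma$ has a smaller index. Distinct sources cannot occupy consecutive positions, so there are at most $\lfloor q/2\rfloor=r$ of them. Every row on $\gamma$ is reached from a source by a path with increasing indices and fewer than $q$ steps.

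Mark each row $i$ independently with probability
$$\pi_i=\min\{1,K(w_i^q/W)^{1/r}\},\qquad K=C\epsilon^{-2}\delta^{-q}.$$
With each marked row, store the $O(1)$ rows reachable from it by such paths. They can be recognized as they arrive.

The final value of $W$ is not known in advance. We therefore give each row a uniform random number, compare it with $\pi_i$ computed from the current value of $W$, and discard marks as $W$ grows. By concavity, the expected number of marks at any time is $O(Kn^{1-1/r})$. By Chernoff's bound, with high probability the number never exceeds $O(Kn^{1-1/r}+\log n)$.

Output the sum of $v(\gamma)/\pi_\gamma$ over the balanced walks whose sources are all marked, where $\pi_\gamma$ is the product of $\pi_i$ over the sources. These walks are stored in full, and the output is unbiased for the sum over balanced walks.

A term with $\pi_\gamma=1$ has no variance. If $\pi_\gamma<1$, then $\pi_\gamma\ge K(\delta w_\gamma)^q/W$, because there are at most $r$ sources. Each term is independent of all but $O(1)$ others. The variance is thus at most
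$$C\sum_\gamma\frac{w_\gamma^{2q}\,W}{K(\delta w_\gamma)^q}=O\Big(\frac{W^2}{K\delta^q}\Big),$$
and Chebyshev's inequality finishes the proof. ∎

## Appendix A: Proof of Proposition 5.4

We use two standard facts about $SO(d)$.

1. *Transportation.* Every $X$ with law $\nu$ can be coupled with a Haar matrix $X_0$ so that $\mathbb E\|X-X_0\|_F^2\le C\,\mathrm{KL}(\nu\,\|\,\mathrm{Haar})/d$. This follows from the log-Sobolev inequality on $SO(d)$ [Mec19, Chapter 5] and [OV00].

2. *Traces of powers.* For Haar $W$ and every $i\ge1$, we have $\mathbb E\operatorname{Tr}W^i\in\{0,1\}$. Indeed, apart from the eigenvalue $1$, the eigenvalues are pairs $e^{\pm\mathrm i\theta}$ with intensity $\frac1\pi\sum_{l=1}^{d'}(1-\cos(2l-1)\theta)$ on $[0,\pi]$ [Mec19, Chapter 3].

**Lemma A.1.** *Let $\tau\ge1$, and let $X,X'$ be independent with density $f\le e^{\tau d}$. For real $c_i$ with $\beta=\sum_{i\ge1}i^2|c_i|<\infty$, put $F(X,X')=\sum_{i\ge1}c_i\operatorname{Tr}\big((X^TX')^i\big)$. Then*
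$$\log\mathbb E\,e^{F(X,X')}\le C(\beta\tau+\beta^2).$$

*Proof.* Telescoping shows that $F$ is $\beta\sqrt d$-Lipschitz in each argument, with respect to $\|\cdot\|_F$. Telescoping in both arguments gives
$$|F(X,X')-F(X_0,X')-F(X,X_0')+F(X_0,X_0')|\le\beta\,\|X-X_0\|_F\,\|X'-X_0'\|_F . \tag{9}$$
Indeed, the $i$-th power yields $i^2$ traces, each containing $(X-X_0)^T$ once, $X'-X_0'$ once, and otherwise only orthogonal factors.

Let $\nu$ be the law on pairs with density proportional to $e^F(f\otimes f)$, and put $\Delta=\mathrm{KL}(\nu\,\|\,f\otimes f)$. The quantity to be bounded equals $\mathbb E_\nu F-\Delta$.

Now draw $(X,X')$ from $\nu$. Their mutual information is at most $\Delta$. Each marginal has divergence at most $\Delta+\tau d$ from Haar measure. Use Fact 1 to couple Haar matrices $X_0$ and $X_0'$ to $X$ and $X'$, in such a way that $X_0,X,X',X_0'$ is a Markov chain. By Cauchy–Schwarz, the right side of (9) has mean at most $C\beta(\tau+\Delta/d)$.

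Consider the pair $(X_0,X')$. By data processing, its mutual information is at most $\Delta$. Since $X_0$ is Haar, this says that the conditional law of $X_0$ given $X'$ has average divergence at most $\Delta$ from Haar measure. Apply Fact 1 conditionally on $X'$, together with the Lipschitz bound and Fact 2. We get
$$|\mathbb EF(X_0,X')|\le\beta+C\beta\sqrt\Delta .$$
The same bound holds for $(X,X_0')$ and $(X_0,X_0')$. So (9) gives, for an absolute constant $C_1$,
$$\mathbb E_\nu F-\Delta\le C_1\beta\big(\tau+\Delta/d+\sqrt\Delta\big)-\Delta .$$
If $\beta\le d/(2C_1)$, the right side is at most $C_1\beta\tau+C_1^2\beta^2/2$. Otherwise the lemma follows from $|F|\le\beta d\le2C_1\beta^2$. ∎

*Proof of Proposition 5.4.* Let $k=|\lambda|\ge1$ and $\tau=d^\alpha$.

**Strips.** Suppose that the Young diagram of $\lambda$ has $\ell$ diagonal cells, so $\ell\le\sqrt k$. For each $a\le\ell$, form a *row strip* from the cell $(a,a)$ and the cells to its right. Form a *column strip* from the cells below $(a,a)$. These strips partition the diagram. Let $k_1,\dots,k_u$ be the sizes of the non-empty strips, so that $u\le2\sqrt k$ and $\sum_bk_b=k$.

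Let $\rho$ be the tensor product of $\mathrm{Sym}^{k_b}\mathbb R^d$ over the row strips and $\bigwedge^{k_b}\mathbb R^d$ over the column strips. Add the strips in order of $a$, each row strip before its column strip. Every intermediate shape is a Young diagram. So by Pieri's rules, $\rho$ contains $S_\lambda(\mathbb R^d)$, and hence $\rho_\lambda$. In particular, $\|\hat f(\rho_\lambda)\|_F\le\|\hat f(\rho)\|_F$.

**The Fourier coefficient.** Let $W=X^TX'$, with $X,X'$ independent of density $f$. For every unitary representation $\pi$,
$$\mathbb E\operatorname{Tr}\pi(W)=\|\hat f(\pi)\|_F^2\ge0 .$$
The generating functions for the characters of the symmetric and exterior powers are $\det(I-zW)^{-1}$ and $\det(I+zW)$. Therefore
$$\Psi(z)=\mathbb E\prod_{\text{row strips }b}\det(I-z_bW)^{-1}\prod_{\text{column strips }b}\det(I+z_bW)$$
is a power series with non-negative coefficients. The coefficient of $\prod_bz_b^{k_b}$ is $\|\hat f(\rho)\|_F^2$.

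Set $z_b=\frac12\min\{1,k_b/\tau\}$. The logarithm of the product of determinants is $\sum_ic_i\operatorname{Tr}W^i$, with $|c_i|\le\sum_bz_b^i/i$. In Lemma A.1 we thus have
$$\beta\le\sum_b\sum_{i\geq1}iz_b^i\le4\sum_bz_b .$$
This gives $\beta\tau\le2k$ and $\beta^2\le4u^2\le16k$. Hence $\Psi(z)\le C^k$, and
$$\|\hat f(\rho_\lambda)\|_F^2\le(2C)^k\prod_b\max\{1,\tau/k_b\}^{k_b}\le(2C)^k\Big(\prod_b\max\{1,d/k_b\}^{k_b}\Big)^{\alpha}. \tag{10}$$

**The dimension.** Every factor in Weyl's dimension formula is at least $1$. Keeping only the roots $e_i-e_j$ gives $D_\lambda\ge\dim S_\lambda(\mathbb R^{d'})$. By the hook-content formula,
$$D_\lambda\ge\prod_{(i,j)\in\lambda}\frac{d'+j-i}{\mathrm{hook}(i,j)}.$$

If the two strips at a diagonal cell have sizes $x$ and $y$, every cell in them has hook length at most $x+y$. Since $(x+y)^{x+y}\le2^{x+y}x^xy^y$, the product of the denominators is at most $2^k\prod_bk_b^{k_b}$.

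A row strip of size $x$ contributes to the numerator
$$d'(d'+1)\cdots(d'+x-1)\ge\max\{(d')^x,x!\}.$$
A column strip has size $y\le d'-1$ and contributes
$$(d'-1)\cdots(d'-y)\ge\big((d'-1)!\big)^{y/(d'-1)}\ge\big((d'-1)/e\big)^y .$$
So each strip contributes at least $(c\max\{d,k_b\})^{k_b}$, and
$$D_\lambda\ge(c/2)^k\prod_b\max\{1,d/k_b\}^{k_b}.$$
Together with (10), this proves the proposition. ∎

## Appendix B: Proof of Lemma 5.5

We follow the idea of [EKLM24] of comparing Haar measure with Gaussian measure. Let $k=|\lambda|$. Let $\Pi$ be the orthogonal projection onto a copy of $\rho_\lambda$ consisting of traceless tensors in $(\mathbb R^d)^{\otimes k}$. Put $M=\mathbb E_{X\sim f}[X^{\otimes k}]\,\Pi$. Then $M=\Pi M\Pi$ and $\|M\|_F=\|\hat f(\rho_\lambda)\|_F$.

Let $\Gamma$ be a standard Gaussian $d\times d$ matrix with polar decomposition $\Gamma=OR$. Here $O$ is Haar on $O(d)$ and independent of the positive definite matrix $R$. Regard the law $f$ as a measure on $O(d)$, where it has density $\tilde f\le2e^s$. Define $\psi(\Gamma)=\operatorname{Tr}(M^T\Gamma^{\otimes k})$. We bound $\mathbb E[\tilde f(O)\psi(\Gamma)]$ from both sides.

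**Lower bound.** By rotation invariance, $\mathbb E\log R=\kappa I$ with $\kappa=\frac1d\mathbb E\log|\det\Gamma|$. The variable $(\det\Gamma)^2$ is a product of independent chi-squared variables with $1,\dots,d$ degrees of freedom, so $\kappa\ge\frac12\log d-O(1)$. For a unit vector $v$, Jensen's inequality gives
$$\mathbb E\,v^TR^{\otimes k}v\ge\exp\big(\mathbb E\,v^T\log(R^{\otimes k})\,v\big)=e^{k\kappa}.$$
Hence
$$\mathbb E[\tilde f(O)\psi(\Gamma)]=\operatorname{Tr}\big(M^TM\,\mathbb ER^{\otimes k}\big)\ge(c\sqrt d)^k\|M\|_F^2 .$$

**Upper bound.** Expand $\mathbb E\psi^2$ by Wick's formula. A pairing that joins two factors from the same copy of $\psi$ contributes zero, by tracelessness. Each of the other $k!$ pairings contributes at most $\|M\|_F^2$.

Take $t=2s/k\ge2$. Gaussian hypercontractivity gives $\|\psi\|_{L^t}\le t^{k/2}\|\psi\|_{L^2}$. Thus
$$\mathbb E[\tilde f(O)\psi(\Gamma)]\le(2e^s)^{1/t}\,t^{k/2}\sqrt{k!}\,\|M\|_F\le(C\sqrt s)^k\|M\|_F .$$
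Comparing the two bounds proves the lemma. ∎
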